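# Compactness for Gaussian Curvature in Hyperbolic Space

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine how complete convex hypersurfaces of constant Gaussian curvature in $\mathbb H^{n+1}$ degenerate. After extraction, a sequence either collapses onto an ideal convex hull of dimension at most $n/2$, or converges smoothly away from a singular set. The supremum of the Hausdorff dimensions of these singular sets is $n-2$ when $n$ is odd and $n-1$ when $n$ is even. In $\mathbb H^4$, the singular set is a locally finite union of complete geodesics. As an application, a convex cocompact hyperbolic manifold of dimension $4$ or $5$ admits smooth convex cores of every boundary curvature $k\in\,]0,1[$ if and only if no closed geodesic is a face of its convex core.

## 1 - Introduction.

### 1.1 Gaussian Curvature and Compactness.

Labourie's theory of surfaces of constant Gaussian curvature rests on a dichotomy: a sequence of such surfaces either subconverges smoothly or wraps round a geodesic [10]. He also showed in [9] that these surfaces foliate the ends of convex cocompact hyperbolic $3$-manifolds. In higher dimensions, Rosenberg and Spruck constructed in [13] complete embedded hypersurfaces of constant Gaussian curvature in $\mathbb H^{n+1}$ with any smooth ideal boundary.

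In [14], Smith recorded the compactness of the Rosenberg–Spruck hypersurfaces as an open question. He replaced Gaussian curvature with special Lagrangian curvature, for which he recovered Labourie's dichotomy. Here we answer the question for Gaussian curvature itself. In $\mathbb H^4$, the answer takes the following form.

**Theorem 1.1.** *For every $k>0$ there exists $N$, and for every $\epsilon>0$ there exists $C$, with the following property. Let $\Sigma$ be the smooth boundary of a convex subset of $\mathbb H^4$, with Gaussian curvature $k$, and let $B$ be a unit ball. There are at most $N$ complete geodesics such that, at all points of $\Sigma\cap B$ at distance at least $\epsilon$ from them, the second fundamental form of $\Sigma$ is bounded by $C$.*

*Remark:* The geodesics cannot be omitted, even for sequences that do not collapse (Lemma 3.2 and Theorem 1.3).

### 1.2 Principal Results - Degenerate Limits.

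Throughout, $n\geqslant3$ and $k>0$. A **body** is a closed, convex, proper subset of $\mathbb H^{n+1}$ with non-empty interior. A **weak solution** is a body whose boundary has Gaussian curvature $k$ in the viscosity sense. Its **singular set** is the set of points where this boundary is not smooth. We say that a body $K$ is **non-collapsed** if there exists $r>0$ such that every unit ball centred on $\partial K$ contains a ball of radius $r$ lying in $K$.

**Theorem 1.2 (Precompactness).** *Let $(K_i)$ be a sequence of weak solutions of curvature $k$ whose boundaries all meet a fixed compact set. After extraction, $(K_i)$ converges to a convex set $K$, and either:*

*(i) $K$ is the convex hull of a set of ideal points, and $1\leqslant\dim K\leqslant n/2$; or*

*(ii) $K$ is a weak solution, and $\partial K_i$ converges smoothly to $\partial K$ away from the singular set of $K$.*

Our main result describes the singular set. We define
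$$D_n=n-2\quad(n\text{ odd}),\qquad D_n=n-1\quad(n\text{ even}).$$

**Theorem 1.3 (Singular Sets).** *Let $S$ be the singular set of a weak solution $K$ in $\mathbb H^{n+1}$.*

*(i) $S$ has Hausdorff dimension at most $D_n$.*

*(ii) If $K$ is non-collapsed, then $S$ has Hausdorff dimension at most $n-2$, whatever the parity of $n$.*

*(iii) If $n=3$, or if $n=4$ and $K$ is non-collapsed, then $S$ is a locally finite union of complete geodesics.*

*Moreover, (i) is optimal. For every $d<D_n$, there exist $k\in\,]0,1[$ and a sequence of smooth solutions of curvature $k$ converging to a weak solution whose singular set has dimension greater than $d$.*

*Remark:* The local theory is due to Caffarelli [3]–[6]. It shows that $S$ is a union of convex hulls of ideal points; Smith develops this description for general curvature functions in [15]. Mooney proved in [11] that singular sets of Monge–Ampère solutions have vanishing $(n-1)$-dimensional measure. He also showed that, for local solutions, the dimension $n-1$ is optimal for every $n\geqslant3$. The upper bound in (i) for even $n$ is therefore his. Theorem 1.3 says that completeness improves this bound precisely when $n$ is odd.

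*Remark:* The mechanism is as follows. Two nearby singular geodesics eventually diverge, while the slope between their support planes remains small. Far enough along, they therefore span a large and almost flat piece of $\partial K$. Such pieces have dimension at most $n/2$. Dimension exactly $n/2$ can occur only where $K$ is thin, and this borderline case accounts for the parity.

### 1.3 Principal Results - Convex Cocompact Manifolds.

Let $M=\mathbb H^{n+1}/\Gamma$ be a non-compact, convex cocompact manifold whose convex core has non-empty interior. A **$k$-core** is a compact, convex set containing the convex core whose lift is a weak solution of curvature $k$. An **edge** of $M$ is a closed geodesic with a lift which is the intersection of the convex hull of the limit set with a support plane.

**Theorem 1.4.** *(i) $M$ has a $k$-core for every $k\in\,]0,1[$. If $M$ has dimension $4$ or $5$, then the singular set of every $k$-core is a finite union of edges.*

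*(ii) In any dimension, if $M$ has an edge, then for all sufficiently small $k$ every $k$-core is singular along it.*

*In particular, in dimensions $4$ and $5$, $M$ has a smooth $k$-core for every $k\in\,]0,1[$ if and only if it has no edge.*

*Remark:* The proof shows that the rotational holonomy of an edge fixes a non-zero normal vector. In dimension $5$, this holonomy typically fixes no such vector. Indeed, since non-trivial word maps are dominant [2], almost every Schottky subgroup of $\mathrm{SO}_0(5,1)$ has no edge.

*Remark:* For the Minkowski problem in flat spacetimes, Bonsante and Fillastre gave in [1] a singular example and a sufficient condition for smoothness.

*Remark:* We treat only embedded hypersurfaces in constant curvature, which is the setting of [13]. We do not address uniqueness, so Theorem 1.4 extends the existence part of [9] and not its foliation statement.

### 1.4 Structure of This Paper.

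(i) In part 2, we define weak solutions and recall their local theory.

(ii) In part 3, we construct barriers and examples.

(iii) In part 4, we prove an estimate for caps and deduce Theorem 1.2.

(iv) In part 5, we prove Theorems 1.1, 1.3 and 1.4.

(v) In the appendix, we obtain the required existence results by Perron's method.

## 2 - Definitions and Local Theory.

### 2.1 Charts.

We view $\mathbb H^{n+1}$ as the projectivised future cone of $\mathbb R^{n+1,1}$. The Klein chart centred at any given point identifies it with the Euclidean unit ball. We write $\overline K$ for the closure of $K$ in the closed ball, and $\Lambda(K)$ for its set of ideal points. Convex sets converge when their closures converge in the Hausdorff sense.

Consider a hypersurface passing through $X$ with Euclidean unit normal $\nu$. Its hyperbolic and Euclidean Gaussian curvatures are related by
$$\kappa=\kappa_E\left(\frac{1-|X|^2}{1-(X\cdot\nu)^2}\right)^{(n+2)/2}.$$
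For convex hypersurfaces, this yields
$$(1-|X|^2)^{(n+2)/2}\kappa_E\leqslant\kappa\leqslant\kappa_E.\tag{2.1}$$

Let $\gamma$ be a geodesic with end points $p$ and $q$, and let $W\subseteq\mathbb R^{n+1,1}$ be the plane it spans. **Adapted coordinates** are linear coordinates $(s,t,w)$, with $w\in W^\perp$, in which the quadratic form is $|w|^2-st$, $p=[1,0,0]$ and $q=[0,1,0]$. We define
$$\rho=\sqrt{t/s},\qquad \hat w=w/\sqrt{st}.$$
The Klein chart $(x,w)$ centred at the point of $\gamma$ where $\rho=\rho_0$ is given by $s=(1+x)/\rho_0$ and $t=\rho_0(1-x)$. In this chart, a point with $\rho=\rho_0$ has coordinates $(0,\hat w)$. The ideal point with $w/s=\rho_0u$ has coordinates
$$(x,w)=\left(\frac{1-|u|^2}{1+|u|^2},\frac{2u}{1+|u|^2}\right).\tag{2.2}$$
The half-space chart with $p$ at $0$ and $q$ at $\infty$ has horizontal coordinate $w/s=\rho\hat w$ and height $h=\rho\sqrt{1-|\hat w|^2}$.

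### 2.2 Weak Solutions.

A body $K$ is a **subsolution** if every smooth hypersurface locally touching $\partial K$ from inside has curvature at least $k$ at the point of contact. It is a **supersolution** if every smooth hypersurface locally touching $\partial K$ from outside, with positive definite second fundamental form, has curvature at most $k$ there. A weak solution is a body with both properties.

In a Klein chart, $\partial K$ is then locally the graph of a convex viscosity solution of $\det D^2u=k\psi(x,u,Du)$, where $\psi$ is smooth and positive. Both properties pass to limits having non-empty interior [7].

A **face** of $K$ is its intersection with a support plane. A point of $\partial K$ is **regular** if it is itself a face. The local theory for $\det D^2u$ bounded between positive constants reads as follows (see also [8]).

**Theorem 2.1 [Caffarelli], [Mooney].** *Let $K$ be a weak solution.*

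*(i) A face which is not a point has no extreme point in $\mathbb H^{n+1}$. It is therefore the convex hull of its ideal points* [3].

*(ii) Every face has dimension less than $n/2$* [6].

*(iii) $\partial K$ is smooth near every regular point. If weak solutions $K_i$ converge to $K$, then their boundaries converge smoothly near such a point* [3]–[5].

*(iv) The set of points in the relative interior of some two-dimensional convex subset of $\partial K$ has Hausdorff dimension at most $n-2$* [11, Section 3].

The singular set is thus the union of the non-trivial faces. By (i), every singular point either belongs to the set described in (iv) or lies on a complete geodesic contained in $\partial K$.

**Lemma 2.2.** *If $K$ is a weak solution and $k\leqslant\tanh^n\tau$, then $K$ lies within distance $\tau$ of the convex hull of $\Lambda(K)$.*

**Proof:** Let $H$ be a half-space whose ideal boundary contains $\Lambda(K)$ in its interior. If $K\not\subseteq H$, then the distance to $H$ attains a positive maximum $d$ on $K$. An equidistant hypersurface, of curvature $\tanh^nd$, then touches $K$ from outside, so $d\leqslant\tau$. The distance to the hull is the supremum of the distances to such half-spaces. $\square$

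We denote by $\mathcal N(\Lambda)$ the closed $1$-neighbourhood of the convex hull of $\Lambda$. Its set of ideal points is $\Lambda$. In part 3 we always suppose that $k<\tanh^n1$, so that $K\subseteq\mathcal N(\Lambda(K))$.

## 3 - Barriers and Examples.

### 3.1 A Barrier Along a Geodesic.

The following barrier is modelled on the singular solutions of Pogorelov [12] and Mooney [11]. It is modified so as to work along the whole of a complete geodesic.

Fix $1\leqslant m\leqslant n/2$ and $0\leqslant\alpha<1$. Fix a geodesic $\gamma$, adapted coordinates, and linear (not necessarily orthonormal) coordinates on $W^\perp$:
$$w=(\xi,\eta,y,z)\in\mathbb R^{m-1}\times\mathbb R^{m-1}\times\mathbb R\times\mathbb R^{n+1-2m}.$$
Hats denote division by $\sqrt{st}$. We define $\sigma=\min(\rho,\rho^{-1})^\alpha$.

**Lemma 3.1.** *For every $C>1$ there exists $k_0>0$ with the following property. Let $K$ be a weak solution with $k<k_0$ such that $p,q\in\Lambda(K)$ and $y\geqslant0$ on $\Lambda(K)$. Suppose that, at every point of $K$:*

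*(a) $|\hat\eta|+|\hat y|+|\hat z|\leqslant C\sigma$ if $\rho\leqslant1$, and $|\hat\xi|+|\hat y|+|\hat z|\leqslant C\sigma$ if $\rho\geqslant1$;*

*(b) $\hat y\geqslant\sigma/C$ if $|\hat w|\geqslant1-1/C$.*

*Then $\gamma\subseteq\partial K$.*

**Proof:** Below, $c$ and $C'$ denote positive constants independent of $K$ and $k$.

**First step: We define the barrier.** Denote $(w_1,w_2,w_3)=(\xi,\eta,z)$, and let $n_i$ be the dimension of $w_i$, so that $\sum n_i=n-1$. Choose $a_1=a_2=a\in\,]1+\alpha,2[$ and $a_3\in\,]1,2[$ such that
$$\sum n_i/a_i=n/2.\tag{3.1}$$
This is possible for $a$ close to $2$. Indeed, $a=2$ gives $a_3=2n_3/(n_3+1)$, which lies in $[1,2[$. When $m\geqslant2$, decreasing $a$ increases $a_3$. When $m=1$, the indices $1$ and $2$ are omitted and $a_3=2-2/n$.

We define
$$G_2(u)=e^{\alpha u}+e^{\alpha u/(a-1)},\qquad G_1(u)=G_2(-u),\qquad G_3(u)=1/\cosh(\alpha u),$$
$$g_i=\sqrt{st}\,G_i(\log\rho),\qquad f_i=|w_i|^{a_i}g_i^{1-a_i},\qquad \Psi=\sum f_i.$$
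Thus $\Psi$ is $C^1$ and homogeneous of degree one. Each $G_i$ satisfies $|G_i'|\leqslant G_i$ and $G_i''\leqslant(1-c)G_i$. For $\rho\leqslant1$, up to bounded factors,
$$G_1\asymp\sigma^{-1/(a-1)},\qquad G_2\asymp G_3\asymp\sigma.\tag{3.2}$$
For $\rho\geqslant1$, the indices $1$ and $2$ are exchanged.

**Second step: We estimate its derivatives.** We compute at any point using the Klein chart centred on $\gamma$ in which this point has $x=0$. There
$$g_i=G_i,\qquad \partial_xg_i=-G_i',\qquad \partial_x^2g_i=G_i''-G_i.$$
Write $r=|w_i|$, and let $dw_i^\perp$ be the component of $dw_i$ orthogonal to $w_i$. Where $r\neq0$,
$$\frac{D^2f_i}{f_i}=a_i(a_i-1)\Big(\frac{dr}r-\frac{dg_i}{g_i}\Big)^2+a_i\frac{|dw_i^\perp|^2}{r^2}-(a_i-1)\frac{\partial_x^2g_i}{g_i}dx^2\geqslant c\Big(dx^2+\frac{|dw_i|^2}{r^2}\Big).$$
In particular, $\Psi$ is convex. Since $a_i<2$,
$$f_i/|w_i|^2=f_i^{1-2/a_i}G_i^{2/a_i-2}\geqslant\Psi^{1-2/a_i}G_i^{2/a_i-2}.$$
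Where no $w_i$ vanishes, (3.1) and (3.2) therefore give, in the variables $(x,\xi,\eta,z)$,
$$\det D^2\Psi\geqslant c\,\Psi^{n-2\sum n_i/a_i}\prod G_i^{n_i(2/a_i-2)}\geqslant c\,\sigma^{2m-n}\geqslant c.\tag{3.3}$$
At points of $K$, (a) and (3.2) give $|\hat w_i|\leqslant C'G_i$, and
$$\hat\Psi\leqslant C'\sigma,\qquad|D\Psi|\leqslant C'.\tag{3.4}$$

**Third step: We find a point of contact.** Let $\epsilon=1/(CC')$. It suffices to show that $y\geqslant\epsilon\Psi$ on $K$, since $\{y=0\}$ is then a support plane containing $\gamma$. Suppose the contrary, so that
$$\delta=\sup_K\frac{\epsilon\Psi-y}{s+t}>0.$$
By (a) and (3.4), this quotient tends to $0$ as $\rho$ tends to $0$ or $\infty$. By (b) and (3.4), it is positive only where $|\hat w|<1-1/C$. The supremum is thus attained at a point $X\in K$ with $|\hat w|<1-1/C$. The convex set $G=\{y+\delta(s+t)\geqslant\epsilon\Psi\}$ contains $K$ and touches it at $X$.

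By the Hessian estimate, every segment of $\partial G$ lies in the line $\{\xi=\eta=z=0,\ y=-\delta(s+t)\}$. The ideal points of this line have $y<0$, so they do not belong to $\Lambda(K)$. By Theorem 2.1, $X$ is therefore a regular point, and $\partial K$ is smooth there. Since $a_i<2$, it follows that no $w_i$ vanishes at $X$. Hence $\partial G$ is also smooth at $X$.

**Final step: We compare curvatures.** In the chart in which $X$ has $x=0$, $\partial G$ is the graph $y=\epsilon\Psi-\delta(s+t)$. The gradient of $\delta(s+t)$ is at most $\delta(\rho+\rho^{-1})=\epsilon\hat\Psi-\hat y$, which is bounded. By (2.1), (3.3) and (3.4), the curvature of $\partial G$ at $X$ is at least some $k_0>0$ independent of $K$. This is absurd when $k<k_0$. $\square$

**Lemma 3.2.** *Let $\Lambda$ be a closed set of ideal points containing $p$ and $q$. Suppose that $\Lambda$ lies in $\{|w|\leqslant Ay\}$, for some $A>0$ and some linear form $y$ on $W^\perp$. For sufficiently small $k$, every weak solution with $\Lambda(K)=\Lambda$ contains $\gamma$ in its boundary.*

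**Proof:** We apply Lemma 3.1 with $m=1$ and $\alpha=0$. Condition (a) is trivial. Let $\Lambda'$ be the set of all ideal points with $|w|\leqslant Ay$. Then $K\subseteq\mathcal N(\Lambda')$, and $\mathcal N(\Lambda')$ is invariant under translation along $\gamma$. The closure of its slice $\{\rho=1\}$ is compact, and satisfies $\hat y\geqslant1/A$ wherever $|\hat w|=1$. This yields (b). $\square$

### 3.2 Thin Ends.

We now show that weak solutions are thin near ideal sets of low dimension. We use a half-space chart with coordinates $(\theta,\zeta,h)\in\mathbb R^{m-1}\times\mathbb R^{n+1-m}\times\,]0,\infty[$. Let $V$ be the Euclidean unit half-ball.

**Lemma 3.3.** *Let $2\leqslant m\leqslant n/2$ and $0<\alpha<1$. Let $f:\mathbb R^{m-1}\to\mathbb R^{n+1-m}$ be $C^{1,\alpha}$ with compact support. Let $\Lambda$ be a closed set of ideal points which avoids the unit sphere of $\mathbb R^n$, and which lies in the graph of $f$ within the ball of radius $3$. There exist $k_1>0$ and $C$ such that every weak solution with $k<k_1$ and $\Lambda(K)=\Lambda$ satisfies*
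$$|\zeta-f(\theta)|\leqslant Ch^{1+\alpha}\quad\text{on }K\cap V.$$

**Proof:** Let $\Phi(\cdot,h)$ be the mollification of $f$ at scale $h$ by an even kernel. For $h\leqslant1$,
$$|\Phi-f|\leqslant C_0h^{1+\alpha},\qquad|D\Phi|\leqslant C_0,\qquad|\partial_h\Phi|+h|D^2\Phi|\leqslant C_0h^\alpha.$$
Every point of $\mathcal N(\Lambda)$ satisfies $h\geqslant e^{-1}\operatorname{dist}((\theta,\zeta),\Lambda)$. There thus exist $A\geqslant1$ and $h_0>0$, independent of $K$, such that $|\zeta-\Phi|\leqslant Ah$ on $K\cap\overline V$, and $h\geqslant h_0$ on $K\cap\partial V$.

Choose $C_1\gg C_0/(1-\alpha)$ such that $C_1h_0^\alpha>A$. Let $\epsilon\geqslant0$ be the least number such that, on $K\cap\overline V$,
$$F:=|\zeta-\Phi|-R\leqslant0,\qquad\text{where }R=C_1h^{1+\alpha}+\epsilon h^{1-\alpha}.$$
It suffices to show that $\epsilon=0$. Suppose the contrary. Since $R\geqslant2Ah$ for small $h$, $F$ vanishes at some point $X\in K\cap\overline V$. At this point, $r:=R/h$ satisfies $C_1h^\alpha\leqslant r\leqslant A$. In particular, $h<h_0$, so $X$ is interior to $V$. Moreover,
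$$(1-\alpha)r\leqslant R'\leqslant2r,\qquad R'-hR''=(1-\alpha^2)r.$$

We dilate so that $X$ has height $1$. The hyperbolic second fundamental form of $\{F=0\}$ is then the restriction of $(D^2F-\partial_hF\cdot\mathrm{Id})/|DF|$ to the tangent space. With $\omega=(\zeta-\Phi)/|\zeta-\Phi|$, and with $\perp$ denoting projection onto $\omega^\perp$,
$$D^2F-\partial_hF\cdot\mathrm{Id}=\frac1r|(d\zeta-d\Phi)^\perp|^2+(R'\,\mathrm{Id}-R''dh^2)+(\omega\cdot\partial_h\Phi\,\mathrm{Id}-\omega\cdot D^2\Phi).$$
The second term is at least $(1-\alpha)r\,\mathrm{Id}$. The third has norm at most $2C_0r/C_1$. All tangential eigenvalues are therefore at least $(1-\alpha)r/2$. By considering the vectors $(0,v,0)$ with $v\perp\omega$, we see that $n-m$ of them are at least $1/r$. Since $|DF|$ is bounded, the curvature of $\{F=0\}$ at $X$ is at least $cr^{2m-n}\geqslant cA^{2m-n}$. This is absurd for small $k$. $\square$

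### 3.3 Construction of Examples.

**Lemma 3.4.** *For every $d<D_n$, there exist $k\in\,]0,1[$ and a closed, proper set $\Lambda$ of ideal points, whose hull has dimension greater than $n/2$, with the following property. Every weak solution of curvature $k$ with $\Lambda(K)=\Lambda$ has singular set of dimension greater than $d$.*

**Proof:** For $n=3$, we use Lemma 3.2. Suppose that $n\geqslant4$, and let $m=\lfloor n/2\rfloor$, so that $D_n=2m-1$.

**First step: We define $\Lambda$.** As in [11], we use a convex function which grows faster than quadratically from every point of a Cantor set. Choose $0<\beta<\alpha<1$ such that $1+2(m-1)\beta>d$. Let $\mathcal C\subseteq[0,1]$ be a standard self-similar Cantor set of dimension $\beta$ containing $0$. Define $v$ by
$$v(0)=v'(0)=0,\qquad v''=\operatorname{dist}(\cdot,\mathcal C)^{\alpha-1}.$$
Since $\alpha>\beta$, the integral of $v''$ over any interval $I$ is $O(|I|^\alpha)$. Thus $\varphi(\theta)=\sum_{i=1}^{m-1}v(\theta^i)$ is $C^{1,\alpha}$. For $\tau_0\in\mathcal C$, we also have $v''(\tau)\geqslant|\tau-\tau_0|^{\alpha-1}$. Hence, for all $\theta_0\in\mathcal C^{m-1}$,
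$$\varphi(\theta)-\varphi(\theta_0)-D\varphi(\theta_0)(\theta-\theta_0)\geqslant c|\theta-\theta_0|^{1+\alpha}.\tag{3.5}$$

Let $\psi=|\theta|^2+\varphi^2$. In reference coordinates $(s,t,\xi,\eta,y,z)$, orthonormal on $W^\perp$, we define the null vectors
$$P(\theta)=(1,\psi,\theta,0,\varphi,0),\qquad Q(\theta)=(\psi,1,0,\theta,\varphi,0).$$
For small $r$, let $\Lambda_1$ and $\Lambda_2$ be the images of $\{|\theta|\leqslant r\}$ under $P$ and $Q$, and let $\Lambda=\Lambda_1\cup\Lambda_2$. Its hull has dimension $2m>n/2$.

**Second step: We find support planes.** Let $\mathcal A$ be the set of pairs $(\theta_1,\theta_2)$ of points of $\mathcal C^{m-1}$ of norm at most $r/2$. Fix such a pair, and denote $p=P(\theta_1)$ and $q=Q(\theta_2)$. Consider the linear form
$$L=y-(A_1s+B_1\cdot\xi)-(A_2t+B_2\cdot\eta).$$
We require $A_1+B_1\cdot\theta$ to be tangent to $\varphi-A_2\psi$ at $\theta_1$, and $A_2+B_2\cdot\theta$ to be tangent to $\varphi-A_1\psi$ at $\theta_2$. For small $r$, this linear system has a unique solution, and $A_1$ and $A_2$ tend to $0$ with $r$. Since $\psi$ is $C^{1,\alpha}$, (3.5) then gives, for $|\theta|\leqslant r$,
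$$L(P(\theta))\geqslant c|\theta-\theta_1|^{1+\alpha},\qquad L(Q(\theta))\geqslant c|\theta-\theta_2|^{1+\alpha}.$$

We now pass to coordinates adapted to $p$ and $q$. The tangent spaces of $\Lambda_1$ at $p$ and of $\Lambda_2$ at $q$ define subspaces of $W^\perp$. These are independent for small $r$, and $L$ vanishes on both. We take them as the new $\xi$- and $\eta$-spaces, with $y=L$. In the chart $w/s$, all points $\lambda\in\Lambda_1$ near $p$ satisfy
$$|\eta|+|y|+|z|\leqslant C|\lambda|^{1+\alpha},\qquad y\geqslant c|\lambda|^{1+\alpha}.\tag{3.6}$$

**Third step: We verify the hypotheses of Lemma 3.1.** Lemma 3.3 applies in the reference half-space chart. Near $p$, the change to the adapted half-space chart multiplies heights by bounded factors, and acts on horizontal coordinates by a smooth map up to $O(h^2)$. Thus, for $k<k_1$, every point of $K$ with small $\rho$ satisfies
$$\rho\hat w=\lambda+O(h^{1+\alpha}),\qquad\lambda\in\Lambda_1,\qquad h=\rho\sqrt{1-|\hat w|^2}.$$
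Since $|\lambda|\leqslant C\rho$, (3.6) yields (a). When $|\hat w|$ is close to $1$, we have $|\lambda|\geqslant\rho/2$ and $h\ll\rho$, so (3.6) also yields (b).

The case of large $\rho$ is symmetric. Over the remaining compact range of $\rho$, (a) is trivial. Condition (b) holds there because $K\subseteq\mathcal N(\Lambda)$ and $y>0$ on $\Lambda\setminus\{p,q\}$. There thus exists $k_0(\theta_1,\theta_2)>0$ such that, for all $k<k_0$, the geodesic from $p$ to $q$ lies in $\partial K$.

**Final step: We estimate the dimension.** The set $\mathcal A$ has positive $2(m-1)\beta$-dimensional Hausdorff measure. By countable subadditivity, there exists $k>0$ such that $\mathcal A_k=\{k_0>k\}$ has positive outer measure. The singular set contains the image of $\mathcal A_k\times[1/3,2/3]$ under the bi-Lipschitz map
$$(\theta_1,\theta_2,\tau)\mapsto[\tau P(\theta_1)+(1-\tau)Q(\theta_2)].$$
Its dimension is therefore at least $1+2(m-1)\beta>d$. $\square$

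## 4 - Compactness.

### 4.1 The Cap Estimate.

We require a version of the volume estimate for sections (see [6] and [11]). Ours holds up to the ideal boundary and needs no bound on slopes.

**Lemma 4.1.** *Let $K$ be a subsolution. In any Klein chart, let $D$ be the intersection of $\overline K$ with a closed half-space. Suppose that $D$ has non-empty interior and lies between two parallel planes at distance $h$. If $D$ contains a $j$-dimensional ball of radius $\delta$, where $n/2<j\leqslant n$, then*
$$\delta^{2j}\leqslant C(n,k)\,h^{2j-n}.$$

**Proof:** Every smooth hypersurface touching $\partial\overline K$ from inside has Euclidean curvature at least $k'=\min(k,1)$. At finite points this follows from (2.1). At ideal points it follows by comparison with the unit sphere.

Let $E$ be the John ellipsoid of $D$, with semi-axes $b_1\geqslant\dots\geqslant b_{n+1}$. We use coordinates along these axes, centred on $E$, so that $E\subseteq D\subseteq(n+1)E$. We orient the last axis so that decreasing $X_{n+1}$ preserves the half-space. Over $E\cap\{X_{n+1}=0\}$, the lower boundaries of $D$ and $\overline K$ then coincide. They form the graph of a convex function $u$ with $-(n+1)b_{n+1}\leqslant u\leqslant0$.

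Define
$$\phi=2(n+1)b_{n+1}\sum_{i\leqslant n}X_i^2/b_i^2.$$
Then $u-\phi$ attains its maximum at an interior point. A translate of the graph of $\phi$ thus touches $\partial\overline K$ from inside, and so
$$k'\leqslant\det D^2\phi=\frac{(4(n+1)b_{n+1})^n}{(b_1\cdots b_n)^2}.$$
Since $b_j\geqslant\delta/(n+1)$, we obtain $\delta^{2j}b_{n+1}^{2(n-j)}\leqslant Cb_{n+1}^n$. The result follows, because $b_{n+1}\leqslant h$. $\square$

### 4.2 The Compactness Theorem.

**Proof of Theorem 1.2:** After extraction, $\overline K_i$ converges to a compact, convex set $\overline K$ having a finite boundary point. If $K$ has non-empty interior, then it is a weak solution, and (ii) follows from Theorem 2.1.

Otherwise $K$ lies in a hyperplane, and the widths of the sets $\overline K_i$ tend to $0$. If $j=\dim K$ were greater than $n/2$, then these sets would contain $j$-dimensional balls of fixed radius. This contradicts Lemma 4.1.

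It remains to show that $\overline K$ has no finite extreme point. Suppose the contrary. By Straszewicz's theorem, it has a finite exposed point, on which we centre the chart. We may suppose that $\overline K\subseteq\{X_{n+1}=0\}$, and that $X_1<0$ on $\overline K\setminus\{0\}$. For small $\delta$, all maxima of $X_1+\delta|X|^2$ over $\overline K$ lie in $\{|X|<1/4\}$.

For any $A>0$, the maxima over $\overline K_i$ of $X_1+\delta|X|^2+AX_{n+1}^2$ accumulate at these points. For large $i$, the corresponding level sets touch $K_i$ from outside with curvature at least $cA\delta^{n-1}$. This is absurd for large $A$. $\square$

## 5 - Degenerate Limits.

### 5.1 Flat Caps and Slopes.

Let $K$ be a weak solution. A **cap of height $\epsilon$** is defined as follows. We take a Klein chart centred at a point of $\partial K$, and a support plane through this point. The cap is the part of $\overline K$ within Euclidean distance $\epsilon$ of this plane.

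We say that an integer $j$ is **admissible** if $n/2<j\leqslant n$, or if $j=n/2$ and $K$ is non-collapsed.

**Lemma 5.1.** *Let $j$ be admissible. For every $\delta>0$, there exists $\epsilon>0$ such that no cap of height $\epsilon$ contains a $j$-dimensional ball of radius $\delta$. If $j>n/2$, then $\epsilon$ depends only on $n$, $k$ and $\delta$.*

**Proof:** For $j>n/2$, this is Lemma 4.1. For $j=n/2$, suppose the contrary, and move the centres of the offending charts to a fixed point by isometries. Since $K$ is non-collapsed, its images subconverge to a weak solution. This limit has a face of dimension at least $n/2$, contradicting Theorem 2.1. $\square$

We represent each support plane by the unit spacelike vector $\nu$ such that $\langle\nu,\cdot\rangle\leqslant0$ on the cone over $\overline K$. The next lemma is where completeness enters. Its estimate is invariant under translation along $\gamma$.

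**Lemma 5.2.** *Let $\gamma\subseteq\partial K$ be a complete geodesic lying in the support plane $\nu$. Let $\nu'$ be another support plane, and let $\nu'^\perp$ be its component in $W^\perp$. If $[s,t,w]\in\overline K$ lies on $\nu'$, then*
$$0\leqslant-\langle\nu,w\rangle\leqslant|\nu'^\perp-\nu|\,|w|.$$

**Proof:** Since $\nu\in W^\perp$, the first inequality is the support property. The vector $(s,t,0)$ is a non-negative combination of the end points of $\gamma$, so it pairs non-positively with $\nu'$. The vector $(s,t,w)$ pairs to zero with $\nu'$. Hence $\langle\nu'^\perp,w\rangle\geqslant0$, and so $-\langle\nu,w\rangle\leqslant\langle\nu'^\perp-\nu,w\rangle$. $\square$

### 5.2 Counting Geodesics.

**Lemma 5.3.** *Let $j$ be admissible. The union of all complete geodesics contained in $\partial K$ has Hausdorff dimension at most $2j-3$. If $j=2$, then only finitely many of these geodesics meet any closed unit ball. If $n=3$, their number is at most $N(k)$.*

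**Proof:** Fix a closed unit ball $B$. For each complete geodesic of $\partial K$ meeting $B$, choose a support plane containing it. The normals of these planes lie in a fixed compact set, and the projections onto the spaces $W^\perp$ are uniformly bounded. Given $\epsilon>0$, we may thus divide these geodesics into at most $C(n,\epsilon)$ families, such that $|\nu'^\perp-\nu|\leqslant\epsilon$ for any two members of one family.

Fix one family, and let $E$ be the set of end points of its members. Let $\gamma$ be a member, with end points $p$ and $q$, and let $r>0$. Consider the Klein chart centred at the point of $\gamma$ where $\rho=r$. By Lemma 5.2, the cap of height $\epsilon$ in this chart contains $\overline\gamma$ and the whole of $E$.

Suppose that $j=2$ and that the family has a second member. One of its end points is distinct from $p$ and $q$. Let $r$ be the value of $|w/s|$ at this point. By (2.2), the cap contains a triangle with vertices $(\pm1,0)$ and $(0,u)$, where $|u|=1$. For small $\epsilon$, this contradicts Lemma 5.1. Each family therefore has only one member, which proves the last two assertions.

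For general $j$, fix $\delta>0$, and consider
$$U=\{u\in W^\perp:\ |u|\leqslant1,\ \text{and some point of }E\text{ has }w/s=ru\}.$$
We claim that, for sufficiently small $\epsilon$, $U$ lies within $\delta$ of a linear subspace of dimension $j-2$. Otherwise, we may choose $u_1,\dots,u_{j-1}\in U$, each at distance greater than $\delta$ from the span of its predecessors. By (2.2), the corresponding ideal points span with $p$ and $q$ a $j$-simplex of volume at least $2\delta^{j-1}/j!$. This simplex lies in the cap, and contains a $j$-dimensional ball of radius $c\delta^{j-1}$. This contradicts Lemma 5.1.

Normalise the adapted coordinates so that $\rho=1$ at a point of $\gamma\cap B$. The charts $w/s$ are then uniformly bi-Lipschitz near $p$ for the visual metric of the centre of $B$. It follows from the claim that, for all $p\in E$ and all small $r$, the set $E\cap B_r(p)$ is covered by $C_1\delta^{2-j}$ balls of radius $\delta r$ centred on $E$. Here $C_1$ depends only on $n$. Upon iterating, we see that $E$ has upper box dimension at most
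$$j-2+\frac{\log C_1}{\log(1/\delta)}.$$
The geodesics of the family lie in a Lipschitz image of $E\times E\times[0,1]$, and there are finitely many families. We conclude by letting $\delta$ tend to $0$ and covering $\mathbb H^{n+1}$ by countably many unit balls. $\square$

### 5.3 Proofs of the Principal Results.

**Proof of Theorem 1.3:** By Theorem 2.1, $S$ is the union of a set of dimension at most $n-2$ and the complete geodesics of $\partial K$. Lemma 5.3 with $j=\lfloor n/2\rfloor+1$ gives (i). For even $n$, the same lemma with $j=n/2$ gives (ii). For $n\in\{3,4\}$, all faces have dimension at most $1$, so $S$ is a union of complete geodesics. Lemma 5.3 with $j=2$ then gives (iii).

To prove optimality, let $k$ and $\Lambda$ be as in Lemma 3.4. Let $(\Lambda_i)$ be a sequence of closed, smoothly bounded neighbourhoods of $\Lambda$ decreasing to $\Lambda$. By Lemma A.1, there exist smooth solutions $K_i$ with $\Lambda(K_i)=\Lambda_i$. By Lemma 2.2, their boundaries meet a fixed compact set, and every limit $K$ satisfies $\Lambda(K)=\Lambda$. The hull of $\Lambda$ has dimension greater than $n/2$, so Theorem 1.2 shows that $K$ is a weak solution. Lemma 3.4 now applies. $\square$

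**Proof of Theorem 1.1:** Let $N\geqslant1$ be as in Lemma 5.3. Suppose that no constant $C$ exists for some $\epsilon$. After applying isometries, we obtain a sequence of counterexamples with the same ball $B$, to which we apply Theorem 1.2.

In case (i), the limit is a complete geodesic, whose $\epsilon$-neighbourhood eventually contains $\Sigma_i\cap B$. In case (ii), the singular set meets $\overline B$ along at most $N$ geodesics. Away from their $\epsilon$-neighbourhoods, the convergence is smooth over $\overline B$. Both cases yield a contradiction. $\square$

**Proof of Theorem 1.4:** Let $\Lambda$ be the limit set of $\Gamma$. Lemma A.1 provides a $\Gamma$-invariant weak solution with ideal boundary $\Lambda$. By Lemma 2.2, its quotient is compact, and is thus a $k$-core.

The lift $K$ of any $k$-core satisfies $\Lambda(K)=\Lambda$, and is non-collapsed by cocompactness. For $n\in\{3,4\}$, its singular set is therefore a locally finite, $\Gamma$-invariant union of complete geodesics. Since $\partial K/\Gamma$ is compact, these project onto finitely many closed geodesics. Each lift is a face of $K$ with end points in $\Lambda$, and so is also a face of the hull of $\Lambda$. This proves (i).

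Now let $\gamma$ be a lift of an edge. In adapted coordinates, there is a linear form $y$ on $W^\perp$ which is positive on $\Lambda\setminus\{p,q\}$. A generator $g$ of the stabiliser of $\gamma$ acts on $w/s$ as $\lambda O$, where $\lambda\neq1$ and $O$ is orthogonal. Let $\overline y$ be the average of $y$ over the compact group topologically generated by $O$.

At each point of $\Lambda\setminus\{p,q\}$, the averaged function is non-negative on this group and positive at the identity. Thus $\overline y$ is $O$-invariant and positive on $\Lambda\setminus\{p,q\}$. In particular, $O$ fixes a non-zero vector. Since $g$ acts cocompactly on $\Lambda\setminus\{p,q\}$, there exists $A$ such that $|w|\leqslant A\overline y$ on $\Lambda$. Lemma 3.2 now gives (ii). $\square$

## A - Perron's Method.

The last assertion of the following lemma recovers the existence theorem of [13].

**Lemma A.1.** *Let $0<k<1$. Let $\Lambda$ be a closed, proper set of ideal points whose hull $H$ has dimension greater than $n/2$. There exists a weak solution $K$ with $\Lambda(K)=\Lambda$ which is invariant under every isometry preserving $\Lambda$. If $\Lambda$ is the closure of a smoothly bounded open set, then $\partial K$ is smooth.*

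**Proof:** Let $K$ be the intersection of all subsolutions containing $H$. It has the required invariance. If $\tanh^n\tau=k$, then the $\tau$-neighbourhood of any half-space is a subsolution. Thus $K$ lies within distance $\tau$ of $H$, and $\Lambda(K)=\Lambda$.

In a Klein chart, choose a $j$-dimensional ball in $H$ with centre $X_0$, where $n/2<j\leqslant n$. Suppose that a support plane of one of our subsolutions passes within distance $h$ of $X_0$. The whole ball then lies within $2h$ of this plane, so Lemma 4.1 bounds $h$ from below. Hence $K$ contains a neighbourhood of $X_0$ and is a body. Its boundary is locally the graph of a supremum of viscosity subsolutions, so $K$ is a subsolution [7].

Suppose that $K$ is not a supersolution. Near some $X\in\partial K$, write $K$ as the epigraph of $u$. There is a smooth function $\phi$, with positive definite Hessian, which touches $u$ from below at $X$, and whose graph has curvature greater than $k$ near $X$. We may suppose that the contact is strict. Then $X$ is an extreme point of $K$, so $X\notin H$. For small $\delta>0$, replacing $u$ near $X$ by $\max(u,\phi+\delta)$ yields a smaller subsolution containing $H$. This is absurd.

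Finally, suppose that $\Lambda$ is smoothly bounded and that $K$ has a non-trivial face, with normal $\nu$. This face contains a complete geodesic $\gamma$. In the adapted chart $w/s$, the set $\Lambda$ contains $0$ and lies on one side of $\nu^\perp$, so $\partial\Lambda$ is tangent to $\nu^\perp$ at $0$. Letting $\rho_0$ tend to $0$ in (2.2), we obtain caps of arbitrarily small height containing $n$-simplices of fixed inradius. This contradicts Lemma 4.1. All points of $\partial K$ are thus regular. $\square$
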